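\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}

\title{Saturation and periodic striped states\\ in the dipolar Ising model in a magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the ground states of the square lattice Ising model with a large nearest neighbor ferromagnetic coupling $J$, dipolar interactions and a uniform field $B$, with no restriction on the competing configurations. We determine the saturation field $B_s$ exactly: it is the field at which a single infinite stripe has zero energy. In contrast with the isotropic continuum model, no bubble does better. We also prove that periodic stripes of two, generally unequal, widths are the only minimizers on explicit magnetization plateaus, which fill a positive fraction of the region $0\le B\le B_s/6$. In the whole of that region the magnetization is asymptotic to $\frac2\pi\arcsin(B/B_s)$.
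\end{abstract}

\section{Background and main results}

The magnetization of a thin film with perpendicular easy axis breaks up into domains. A perpendicular field shrinks the domains opposed to it, and removes them altogether at the \emph{saturation field}. We ask which patterns are selected along the way in the simplest lattice model of such a film. On the torus $\Lambda_L=\Z^2/L\Z^2$, $L\ge3$, its Hamiltonian is
\begin{equation}\label{eq:H}
\mathcal H_L(\sigma)=-\frac J2\sum_{|x-y|=1}(\sigma_x\sigma_y-1)+\frac12\sum_{x,y\in\Lambda_L}\sum_{m\in\Z^2}\frac{\sigma_x\sigma_y-1}{|x-y+Lm|^3}-B\sum_{x\in\Lambda_L}(\sigma_x-1),
\end{equation}
where $\sigma_x=\pm1$ and the terms with $x=y$ are omitted. We identify $\sigma$ with its periodic extension to $\Z^2$, and write $e_0=\lim_{L\to\infty}L^{-2}\min\mathcal H_L$.

Most rigorous work on \eqref{eq:H} concerns $B=0$. Giuliani, Lebowitz and Lieb \cite{GLL06} showed by reflection positivity that periodic stripes are optimal among one-dimensional configurations. Fermi and Giuliani \cite{FG} enlarged the class to all configurations with straight domain walls, and stated the unrestricted problem as a conjecture. When the dipolar exponent $3$ is replaced by $p>4$, that problem was solved by Giuliani and Seiringer \cite{GS16}; see \cite{GR19,DR19} for continuum analogues.

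A field breaks the spin flip symmetry on which the reflections rely. Unequal stripes are known to be optimal in some continuum models: in one dimension \cite{GLL09}, for rapidly decaying anisotropic kernels close to the ferromagnetic transition \cite{DR21}, and for the Ohta--Kawasaki energy at small asymmetry \cite{R26b}, following \cite{R26a} in the symmetric case. For the dipolar interaction in two dimensions, the accepted picture comes from comparing trial states in an isotropic continuum model \cite{GD82,KP93,NV95}. It predicts unequal stripes in weak fields and a lattice of bubbles up to saturation, where a disk beats a stripe by about $8\%$. On the lattice, simulations at moderate couplings report bubbles in some cases \cite{DM10} and find none at low temperature in others \cite{C11}.

Our first result identifies the saturation field. Let $P$ be the total length of the Peierls contours of $\sigma$. Let $N$ be the number of its \emph{corners}, that is, of dual vertices at which a horizontal and a vertical contour edge meet. Put $v(n)=\sum_{m\in\Z}(n^2+m^2)^{-3/2}$ and
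\begin{equation}\label{eq:Bs}
B_s=B_s(J):=\max_{w\in\mathbb N}\frac2w\Big(\sum_{n\ge1}v(n)\min\{n,w\}-J\Big),\qquad \lambda:=\frac4{B_s}.
\end{equation}
Thus $B_s$ is the field below which a single infinite stripe of minus spins has negative energy. The length $\lambda$ is the width of that stripe, up to $O(1)$, and is of order $e^{J/2}$. Throughout, $c$ and $C$ are positive constants independent of $J,B,L,\sigma$.

\begin{theorem}\label{thm:sat}
There exists $J_0$ such that the following holds for $J\ge J_0$.

(i) At $B=B_s$ one has $\mathcal H_L(\sigma)\ge cJN$ for all $L$ and $\sigma$. The state $\sigma\equiv1$ is the only minimizer of $\mathcal H_L$ if $B\ge B_s$. It is not a minimizer if $B<B_s$ and $L$ is large.

(ii) Let $B=bB_s$ with $\frac12\le b<1$, and let $\sigma$ minimize $\mathcal H_L$. Then $N\le C(1-b)P/J$. Moreover, every finite nearest neighbor cluster of minus spins has at least $c\lambda^2/(1-b)$ sites, and perimeter at least $c\lambda/(1-b)$.
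\end{theorem}

In particular, bubbles of the natural size $\lambda$ are absent from the ground states in a range of fields below $B_s$ whose relative width does not depend on $J$.

Our second result concerns weak fields. Let $\sigma_s(h_-,h_+)$ be the periodic state in which minus stripes of width $h_-$ alternate with plus stripes of width $h_+$. Let $D=h_-+h_+$ be its period and $\mathcal E(h_-,h_+)$ its energy per site. For $\omega>0$ set
\begin{equation}\label{eq:rho}
\rho(\omega)=\frac{\omega^2}{\sinh^2(\omega/2)}\sum_{j\in\Z}\Big(1-\frac{4\pi^2j^2}{\omega^2}\Big)_+^{1/2},\qquad
\gamma_\pm(\omega)=\frac{\tanh(\omega h_\mp/2)}{\tanh(\omega h_-/2)+\tanh(\omega h_+/2)},
\end{equation}
and introduce the strictly concave functions
\begin{equation}\label{eq:V}
V_\pm(\ell)=\int_0^\infty\rho\,\gamma_\pm^2\,\frac2\omega\tanh\frac{\omega\ell}2\,d\omega .
\end{equation}
The \emph{plateau} $\mathcal P(h_-,h_+)$ is the parallelogram in the $(J,B)$ plane given by
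\begin{equation}\label{eq:plateau}
\begin{gathered}
2J=\sum_\pm\big(V_\pm(h_\pm)-p_\pm h_\pm\big),\qquad B=p_--p_+,\\
V_\pm(h_\pm+1)-V_\pm(h_\pm)\le p_\pm\le V_\pm(h_\pm)-V_\pm(h_\pm-1).
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:weak}
(i) Let $h_-\le h_+\le\frac54h_-$ be sufficiently large integers and let $(J,B)\in\mathcal P(h_-,h_+)$. Then, for all $L$ and $\sigma$,
\begin{equation}\label{eq:main}
\mathcal H_L(\sigma)\ge L^2\mathcal E(h_-,h_+)+cJN.
\end{equation}
If $D$ divides $L$, the minimizers of $\mathcal H_L$ are precisely\footnote{The plateau $\mathcal P(h,h)$ has two vertices on the line $B=0$, shared with $\mathcal P(h\pm1,h\pm1)$. There the neighboring striped states are minimizers too, if their period divides $L$.} the translates of $\sigma_s(h_-,h_+)$ and of its rotation by $90^\circ$.

(ii) Let $J$ be sufficiently large and $B=bB_s$, with $0\le b\le\frac16$. Then \eqref{eq:main} holds for suitable $h_\pm$, with $\mathcal E(h_-,h_+)$ replaced by $\mathcal E(h_-,h_+)-C\lambda^{-3}$. Moreover,
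\begin{equation}\label{eq:arcsin}
e_0=-\frac{2B_s}\pi\Big(\sqrt{1-b^2}-b\arccos b\Big)+O(\lambda^{-2}),\qquad m=\frac2\pi\arcsin b+O(\lambda^{-1/2}),
\end{equation}
where $m$ is any limit point, as $L\to\infty$, of the magnetization per site of minimizers.
\end{theorem}

The plateaus have disjoint interiors and area of order $\lambda^{-3}$, and there are of order $\lambda^2$ of them per unit interval of $J$. They therefore occupy a fraction of the region $0\le B\le B_s/6$ that stays positive as $J\to\infty$. They also cover the line $B=0$ for large $J$, so that the conjecture in \cite{FG} is contained in part (i). The law \eqref{eq:arcsin} is the one found within the striped ansatz in \cite{KP93,NV95}.

\begin{remark}
We do not determine the ground states for $B_s/6<B<B_s$, apart from the plateaus that reach slightly beyond $B_s/6$. Between the plateaus, part (ii) bounds the density of corners by $C/(J\lambda^3)$, so that a typical box of side $\lambda^{3/2}$ is exactly striped, but it does not exclude corners altogether.
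\end{remark}

Neither proof uses reflection positivity. For Theorem \ref{thm:sat} we split the energy into the contributions of rows and columns and a positive cross term, as in \cite{GR19,DR19}. The cross term counts rectangles that contain a net corner, and so it is subadditive when a rectangle is cut in two. A suitable superposition of random cuts turns it into exactly the quantity needed to compensate for having counted each minus spin both in its row and in its column.

For Theorem \ref{thm:weak} we write the dipolar energy, up to $O(1)$ per corner, as a superposition of local variational problems. We test these with functions of the distance from the contours, following a classical idea of Makai and P\'olya \cite{Ma59,Po60}. A closed contour then loses an amount proportional to $2\pi$ on its outside. Being made of horizontal and vertical edges, it gains an amount proportional to $8$ on its inside. The difference between these two numbers leaves room for the field. Contours that are too small for this argument are removed by means of Theorem \ref{thm:sat}.

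\section{Optimality of a single stripe at saturation}

In this section we prove Theorem \ref{thm:sat}.

\subsection{Rows, columns and corners}

Let $E$ be the union of the unit squares centered at the minus spins, and let $\chi$ be its indicator. Areas, lengths and integrals in $x$ refer to one period. The estimates of this section apply, with the same proofs, to finite sets $E$ in the infinite lattice. Set $K(z)=|z|^{-3}$ and
\[
g(z)=\frac12\int\chi(x)\big[\chi(x+z)+\chi(x+\bar z)\big]dx,\qquad\bar z=(z_1,-z_2).
\]
Then $\mathcal H_L=2F$, where
\[
F=JP-G+B|E|,\qquad G=G(E)=\sum_{n\ne0}K(n)\big(|E|-g(n)\big).
\]
We have $|E|-g(z)=\frac14\|\chi(\cdot+z)-\chi\|_1+\frac14\|\chi(\cdot+\bar z)-\chi\|_1$. This function of $z$ is therefore subadditive, and $G$ is subadditive under symmetric differences.

The Fourier transform of $y\mapsto(n^2+y^2)^{-3/2}$ at $k$ is $2|k|K_1(|k|n)/n=2\int_{|k|}^\infty\sqrt{\omega^2-k^2}\,e^{-\omega n}d\omega$, where $K_\nu$ denotes the modified Bessel function. Poisson summation gives
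\begin{equation}\label{eq:v}
v(n)=\int_0^\infty\rho(\omega)\frac{2\sinh^2(\omega/2)}\omega\,e^{-\omega n}d\omega=\frac2{n^2}+O(e^{-n}).
\end{equation}
The weight $\rho$ is positive, bounded and integrable, and $|\rho(\omega)-4|\le C\omega^2$. By \eqref{eq:v}, $2\sum_nv(n)\min\{n,w\}=G_1(w)$, where
\[
G_1(y):=\int_0^\infty\rho(\omega)\frac{1-e^{-\omega y}}\omega\,d\omega,\qquad G_1'(y)=\frac4y+O(y^{-3}).
\]

Let $w_0$ be the least integer with $\sum_{n\le w_0}nv(n)\ge J$. Write $v=v_<+v_>$, with $v_<\ge0$ supported in $[1,w_0]$, $v_>\ge0$ supported in $[w_0,\infty)$, and $\sum_nnv_<(n)=J$. Then $\sum_nv(n)\min\{n,w\}-J\le w\sum_nv_>(n)$, with equality at $w=w_0$. Hence
\begin{equation}\label{eq:lambda}
B_s=2\sum_nv_>(n),\qquad\lambda=w_0+O(1),\qquad2J=G_1(\lambda)-4+O(\lambda^{-1}).
\end{equation}
In particular, $B_s(J\pm2)=e^{\mp1}B_s(J)(1+O(\lambda^{-1}))$.

We call
\[
q_z(x)=\chi(x)-\chi(x+z_1e_1)-\chi(x+z_2e_2)+\chi(x+z)
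\]
the \emph{charge} of the rectangle with lower left vertex $x$ and sides $z_1,z_2\ge0$, and we put
\[
X(z)=\frac14\int|q_z|,\qquad\widetilde X(z)=\frac14\int q_z^2=|E|-g(z_1,0)-g(0,z_2)+g(z).
\]
Clearly $X\le\widetilde X\le2X$. The functions $X$ and $g$ interpolate their lattice values bilinearly, that is, by means of the hat function $\Theta(z)=(1-|z_1|)_+(1-|z_2|)_+$.

A plaquette is charged if and only if its center is a corner, so $N/4\le X(1,1)\le N/2$. If $N=0$, the configuration depends on one coordinate only. Charges add when a rectangle is cut in two. Consequently $X$ is subadditive in each variable, and for $n,n'\in\mathbb N^2$
\begin{equation}\label{eq:lip}
X(z)\le\tfrac N2z_1z_2,\qquad|X(n)-X(n')|\le\tfrac N2\big(|n_1-n_1'|\,n_2+n_1'\,|n_2-n_2'|\big).
\end{equation}

Let $k$ be a summable kernel with the symmetries of the square, and let $\bar k(n)=\sum_mk(n,m)$. The formula for $\widetilde X$ gives
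\begin{equation}\label{eq:split}
\sum_nk(n)\big(|E|-g(n)\big)=2\sum_{n\ge1}\bar k(n)\big(2|E|-g(n,0)-g(0,n)\big)-4\sum_{n_1,n_2\ge1}k(n)\widetilde X(n).
\end{equation}
Let $P_1,P_2$ be the lengths of the vertical and horizontal contours. As in \cite{R26a}, we use the defect in the translation inequality,
\[
\delta(n)=\tfrac12(n_1P_1+n_2P_2)-|E|+g(n)=\delta(n_1,0)+\delta(0,n_2)+\widetilde X(n),\qquad n_1,n_2\ge0.
\]
It is superadditive and vanishes at $e_1$ and $e_2$. It is therefore nonnegative and nondecreasing in each variable, and
\begin{equation}\label{eq:delta}
\delta(n)\ge\min\{n_1,n_2\}\,\delta(1,1)\ge\tfrac N4\min\{n_1,n_2\}.
\end{equation}
By \eqref{eq:split} and \eqref{eq:lambda}, the value $F_s$ of $F$ at $B=B_s$ is
\begin{equation}\label{eq:Fs}
\begin{split}
F_s={}&2\sum_nv_<(n)\big(\delta(n,0)+\delta(0,n)\big)\\
&+2\sum_nv_>(n)\big(g(n,0)+g(0,n)-|E|\big)+4\sum_{n_1,n_2\ge1}K(n)\widetilde X(n).
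\end{split}
\end{equation}
Only the middle term can be negative. We shall prove the following bound.

\begin{proposition}\label{prop:sat}
If $J$ is large and $n_0=\lfloor\lambda/4\rfloor$, then $F_s\ge c\big(JN+\lambda^{-1}\delta(n_0,n_0)\big)$.
\end{proposition}

\subsection{Cutting rectangles}

The loss in subadditivity under a uniformly distributed vertical cut is
\[
d_1(z)=\frac1{z_1}\int_0^{z_1}\big[X(y,z_2)+X(z_1-y,z_2)-X(z)\big]dy\ge0.
\]
We define $d_2$ likewise for horizontal cuts. It is convenient to use the variables
\[
(s,t)=(\lambda/z_1,\lambda/z_2),\qquad r=\sqrt{s^2+t^2},\qquad\psi(s,t)=\frac{X(z)}{z_1z_2}\le\frac N2,
\]
in which $K(z)X(z)\,dz=\lambda\,\psi\,r^{-3}ds\,dt$. We parametrize the arc $r=1$ by $(s,t)=(\cos\theta,\sin\theta)$.

\begin{lemma}\label{lem:cut}
The quantity
\[
T:=\lambda\int_{r>1}\psi\,r^{-3}ds\,dt-\lambda\int_0^{\pi/2}\psi(\cos\theta,\sin\theta)\,d\theta
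\]
satisfies
\[
T\ge c\lambda^{-3}\Big(\int_{[2\lambda,4\lambda]\times[0,\lambda]}d_1\,dz+\int_{[0,\lambda]\times[2\lambda,4\lambda]}d_2\,dz\Big).
\]
\end{lemma}

\begin{proof}
A change of variables gives
\[
\frac{d_1(z)}{z_1z_2}=2s^2\int_s^\infty\psi(s',t)\frac{ds'}{s'^3}-\psi(s,t).
\]
Let $A_1$ be the sum of the measure $3t^2r^{-5}ds\,dt$ on $\{r>1\}$ and the measure $\cos^2\theta\,d\theta$ on the arc. On each line of constant $t$, the measure $s^2A_1$ is the distributional derivative of $s^3r^{-3}\mathbf 1_{r>1}$. By Fubini's theorem,
\[
\int\frac{d_1}{z_1z_2}\,dA_1=2\int_{r>1}\psi\,r^{-3}ds\,dt-\int\psi\,dA_1.
\]
The same holds for $d_2$ and the mirror image $A_2$ of $A_1$. The sum $A_1+A_2$ equals $3r^{-3}ds\,dt$ on $\{r>1\}$ and $d\theta$ on the arc. Adding the two identities, we obtain
\[
T=\lambda\int\frac{d_1}{z_1z_2}\,dA_1+\lambda\int\frac{d_2}{z_1z_2}\,dA_2.
\]
The first term is at least $3\lambda^{-3}\int_{r>1}d_1\,s^3t^5r^{-5}dz$, and $s^3t^5r^{-5}\ge c$ for $s\in[\frac14,\frac12]$ and $t\ge1$. The second term is symmetric.
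\end{proof}

Let $\nu$ be the sum of the measure $st\,r^{-3}ds\,dt$ on the quarter disk $\{r<1\}$ and the measure $\cos\theta\sin\theta\,d\theta$ on the arc. The definition of $T$ can be rewritten as
\begin{equation}\label{eq:nu}
4\int_{\R_+^2}KX\,dz=4T+B_s\int X\,d\nu.
\end{equation}
The $s$-marginals of the two parts of $\nu$ are $(1-s)\,ds$ and $s\,ds$. So $\nu$ is a probability measure with \emph{uniform} marginals on $(0,1)$. Under $\nu$, each side $z_i$ has density $\lambda z_i^{-2}$ on $(\lambda,\infty)$, which is the continuum version of the probability distribution $2v_>/B_s$. This allows us to combine the last two terms of \eqref{eq:Fs}.

To this end, let
\[
W(z)=X(z)+g(z_1,0)+g(0,z_2)-|E|.
\]
Inspecting the values of $\chi$ at the vertices of a rectangle, we see that $W(z)$ is the integral in $x$ of a function equal to $1$ if four vertices lie in $E$, to $\frac12$ if exactly three do, and to $0$ otherwise. Set $S=\lambda^{-3}\int_{[2\lambda,4\lambda]^2}W\,dz$.

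\begin{lemma}\label{lem:couple}
If $J$ is large, then
\[
F_s\ge2\sum_nv_<(n)\big(\delta(n,0)+\delta(0,n)\big)+4T+cS-CN.
\]
\end{lemma}

\begin{proof}
Draw $z$ from $\nu$. Round its coordinates independently to adjacent integers $n_1',n_2'$, with conditional means $z_1,z_2$. By bilinearity, $\mathbb EX(n')=\int X\,d\nu$.

The probabilities of $[j,\infty)$ under the law of $n_i'$ and under $2v_>/B_s$ are, respectively,
\[
\int_{j-1}^j\min\{1,\lambda/y\}\,dy\qquad\text{and}\qquad\min\Big\{1,\frac\lambda2\sum_{n\ge j}v(n)\Big\}.
\]
For both laws the quantile with upper tail $u$ is $\lambda/u+O(1)$. For $j\ge\lambda+C$, both tails equal $\lambda/(j-\frac12)+O(\lambda j^{-3})$, while the mass at $j$ is of order $\lambda j^{-2}$. Apply the monotone coupling of the two laws independently in each coordinate. This produces $n=(n_1,n_2)$, with both marginals equal to $2v_>/B_s$, such that
\[
|n_i-n_i'|\le C,\qquad\mathbb P(n_i\ne n_i'\mid z,n')\le C/n_i'\quad\text{if }n_i'\ge\tfrac32\lambda.
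\]
In particular, this conditional probability is always at most $C\lambda/n_i'$. By \eqref{eq:lip},
\[
\mathbb E|X(n)-X(n')|\le C\lambda N\int\Big(\frac st+\frac ts\Big)d\nu=C\pi\lambda N.
\]
Moreover $\mathbb EW(n)\ge\frac12\int_{z\in[2\lambda,4\lambda]^2}W\,d\nu\ge c\lambda S$. The middle term of \eqref{eq:Fs} is therefore
\[
B_s\,\mathbb E\big[W(n)-X(n)\big]\ge cS-B_s\int X\,d\nu-CN.
\]
For the last term of \eqref{eq:Fs}, note that $|K(n)-\int K(z)\Theta(z-n)\,dz|\le C|n|^{-5}$ when $n_1,n_2\ge1$. By \eqref{eq:lip} and $\widetilde X\ge X$, that term is at least $4\int_{\R_+^2}KX\,dz-CN$. We conclude by \eqref{eq:nu}.
\end{proof}

\subsection{The cost of corners}

Next we show that a charged rectangle is always detected by one of the remainders $T$ and $S$.

\begin{lemma}\label{lem:detect}
One has $\int_{[0,\lambda]^2}KX\,dz\le C(T+S)$.
\end{lemma}

\begin{proof}
We first bound $Y:=\lambda^{-3}\int_{[0,\lambda]^2}X\,dz$. A charged rectangle either has a vertex in $E$ whose two neighbors are not in $E$, or has exactly one vertex outside $E$. Up to one of four reflections, we may assume that this special vertex is the upper right one, $x+z$.

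Let $z\in[0,\lambda]^2$ and $u\in[2\lambda,3\lambda]^2$. The function $\eta(y)=\chi(y,x_2+z_2)-\chi(y,x_2)$ takes a value $\epsilon=\pm1$ at $y=x_1+z_1$ and a different value at $y=x_1$. If $\eta(x_1+z_1+u_1)\ne\epsilon$, then the rectangle of sides $(z_1+u_1,z_2)$ is cut, at distance $z_1$ from its left side, into two parts with charges of opposite signs. This event contributes to $d_1$. The analogous event in the vertical direction contributes to $d_2$.

Suppose that neither event occurs. If $\epsilon=1$, the rectangle of sides $u$ based at $x+z$ has at least three vertices in $E$. If $\epsilon=-1$, the same is true of the rectangle of sides $z+u$ based at $x$. In both cases we get a contribution to $W$ on $[2\lambda,4\lambda]^2$. Integrating over $x,z,u$ and using Lemma \ref{lem:cut}, we find $Y\le C(T+S)$.

Now let $z_1,z_2\ge\lambda$. Divide each side into equal pieces of length between $\lambda/2$ and $\lambda$, and cut each piece at a uniformly distributed point. Subadditivity gives $X(z)\le Cz_1z_2Y/\lambda$, so that $\lambda\psi\le CY$ on the arc $r=1$. Since $[0,\lambda]^2\subset\{r>1\}$, the integral in the statement is at most $T+CY$.
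\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sat}]
Use $\delta(n)\le\delta(n_1,0)+\delta(0,n_2)+2X(n)$, together with $v_<=v$ on $[1,\lambda/2]$. Lemmas \ref{lem:couple} and \ref{lem:detect} then give
\[
F_s\ge c\sum_{1\le n_1,n_2\le\lambda/2}K(n)\delta(n)-CN.
\]
The sum is at least $cN\log\lambda$ by \eqref{eq:delta}, and at least $c\,\delta(n_0,n_0)/\lambda$ by monotonicity. Since $\log\lambda\ge cJ$, the error $CN$ is absorbed for large $J$.
\end{proof}

\subsection{Excluding small droplets}

The following consequence of Proposition \ref{prop:sat} is needed for both theorems.

\begin{lemma}\label{lem:small}
Let $J$ be large. If a finite set $U$ has perimeter $P(U)\le2.75\,\lambda$, then
\[
JP(U)-G(U)-0.18\,B_s|U|\ge cJN(U).
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:sat} with $J-2$ in place of $J$. The left side is at least
\[
2P(U)-\big(e+0.18+o(1)\big)\frac4\lambda|U|+cJN(U).
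\]
Now use $|U|\le P(U)^2/16$ and $2.75\,(e+0.18)<8$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sat}]
(i) The inequality follows from Proposition \ref{prop:sat}. If $F_s=0$, then $N=0$, and we may assume $g(0,n)=|E|$ for all $n$. By \eqref{eq:Fs}, $g(n,0)=0$ for large $n$. Taking for $n$ a multiple of $L$, we get $E=\emptyset$. The claim for $B\ge B_s$ follows. If $B<B_s$ and $L$ is large, a single stripe of width $w_0$ has negative energy.

(ii) Let $E$ be any periodic or finite set with $F\le0$. Applying Proposition \ref{prop:sat} at $J+2$, we obtain $2P\ge(B-B_s(J+2))|E|$, whence $|E|\le4\lambda P$. Applying it at $J$, we obtain
\begin{equation}\label{eq:near}
c\big(JN+\lambda^{-1}\delta(n_0,n_0)\big)\le(1-b)B_s|E|\le16(1-b)P.
\end{equation}
A minimizer has $F\le0$, so the bound on $N$ follows.

Let $U$ be a finite minus cluster of a minimizer. By subadditivity of $G$, flipping $U$ lowers $F$ by at least $JP(U)-G(U)+B|U|$. This quantity is therefore nonpositive. Hence \eqref{eq:near} applies to $U$, and $P(U)>2.75\,\lambda$ by Lemma \ref{lem:small}. It remains to show that $\delta(n_0,n_0)\ge n_0^2/16$ for the set $U$.

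Call \emph{chord} a maximal horizontal or vertical run of sites. A chord of $U$ of length $\ell$ contributes at least $(n_0-\ell)_+$ to $\delta(n_0,0)+\delta(0,n_0)$. If the desired bound fails, fewer than $n_0/8$ of the $P(U)/2$ chords have length at most $n_0/2$. Choose $\lceil n_0/2\rceil$ consecutive sites on a longer chord. At least $3n_0/8$ of them lie on perpendicular chords longer than $n_0/2$. So $U$ meets at least $3n_0^2/16$ cosets of $n_0\Z^2$. A nonempty finite subset of a coset has at least four charged cells. Hence $X(n_0,n_0)\ge3n_0^2/16$, a contradiction.
\end{proof}

\section{Periodic stripes in a weak field}

In this section we prove Theorem \ref{thm:weak}. We fix $A>0$, on which the constants may depend, and large integers $h_-\le h_+\le\frac54h_-$. We assume that
\begin{equation}\label{eq:param}
\begin{gathered}
|p_\pm-V_\pm'(h_\pm)|\le AD^{-2},\qquad M_\pm:=\max_{\ell\in\mathbb N}\big(V_\pm(\ell)-p_\pm\ell\big),\\
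2J=M_-+M_+,\qquad B=p_--p_+.
\end{gathered}
\end{equation}
By \eqref{eq:V}, $-V_\pm''(\ell)$ is bounded above and below by multiples of $D^{-2}$ for $\ell\in[D/4,D]$. So \eqref{eq:param} holds on $\mathcal P(h_-,h_+)$, with a fixed $A$ and with the maxima attained at $h_\pm$. Our goal is the following bound.

\begin{proposition}\label{prop:weak}
If \eqref{eq:param} holds and $D$ is large, then $F\ge-p_+L^2+cJN$ for all $L$ and $\sigma$.
\end{proposition}

\subsection{Preliminary estimates}

We first locate the parameters.

\begin{lemma}\label{lem:asym}
Assume \eqref{eq:param} and let $f=h_-/D$. Then
\[
\lambda=\frac{D\sin\pi f}\pi+O(1),\qquad\frac B{B_s}=\cos\pi f+O(D^{-1}),\qquad p_+=\frac4D(1-\pi f\cot\pi f)+O(D^{-2}).
\]
\end{lemma}

\begin{proof}
We use $|\rho-4|\le C\omega^2$ and the standard integral
\begin{equation}\label{eq:int}
\int_0^\infty\frac{\sinh^2\alpha y}{\sinh^2y}\,dy=\frac{1-\pi\alpha\cot\pi\alpha}2,\qquad0<\alpha<1.
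\end{equation}
They give
\begin{equation}\label{eq:Vprime}
V_\pm'(h_\pm)=\int_0^\infty\rho\,\frac{\sinh^2(\omega h_\mp/2)}{\sinh^2(\omega D/2)}\,d\omega=\frac4D\Big(1-\frac{\pi h_\mp}D\cot\frac{\pi h_\mp}D\Big)+O(D^{-3}).
\end{equation}
Next, $\sum_\pm V_\pm(h_\pm)=\int_0^\infty2\rho\,Q\,\omega^{-1}d\omega$, where
\[
Q=\gamma_\pm\tanh\frac{\omega h_\pm}2=\frac{\sinh(\omega h_-/2)\sinh(\omega h_+/2)}{\sinh(\omega D/2)}.
\]
For $y>0$ one has
\[
\int_0^\infty\big(2Q-1+e^{-\omega y}\big)\frac{d\omega}\omega=\log\frac{D\sin\pi f}{\pi y}.
\]
Indeed, the two sides have the same derivatives in $h_\pm$ by \eqref{eq:int}, and the same limit as $h_+\to\infty$. With $y=D\sin(\pi f)/\pi$ we get $\sum_\pm V_\pm(h_\pm)=G_1(y)+O(D^{-2})$.

Finally, $M_\pm=V_\pm(h_\pm)-p_\pm h_\pm+O(D^{-2})$ by the lower bound on $-V_\pm''$, and $\sum_\pm p_\pm h_\pm=4+O(D^{-1})$ by \eqref{eq:Vprime}. Thus $2J=G_1(y)-4+O(D^{-1})$. Comparison with \eqref{eq:lambda} gives $\lambda=y+O(1)$. The other two claims follow from \eqref{eq:Vprime}.
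\end{proof}

Since $\frac49\le f\le\frac12$, we have $|B|\le0.18\,B_s$ for large $D$. The next lemma replaces the dipolar energy by a superposition of local problems.

\begin{lemma}\label{lem:yuk}
One has $|G-\widehat G|\le CN$, where
\begin{equation}\label{eq:Ghat}
\widehat G=\int_0^\infty d\omega\,\rho(\omega)\min_{u\in H^1(\R^2/L\Z^2)}\int\Big((\chi-u)^2+\frac{|\nabla u|^2}{\omega^2}\Big)dx.
\end{equation}
\end{lemma}

\begin{proof}
The minimizer is $R_\omega*\chi$, where $R_\omega(z)=\frac{\omega^2}{2\pi}K_0(\omega|z|)$, and the minimum is $\int R_\omega(z)(|E|-g(z))\,dz$. Hence $\widehat G=\sum_nk(n)(|E|-g(n))$, with
\[
k(n)=\int d\omega\,\rho(\omega)\int R_\omega(z)\Theta(z-n)\,dz.
\]
The marginal of $R_\omega$ is $\frac\omega2e^{-\omega|z_1|}$. By \eqref{eq:v}, it follows that $\bar k(n)=v(n)$ exactly, for all $n\ge1$. Furthermore $\int4R_\omega(z)\,d\omega=|z|^{-3}$ and $\int\omega^2R_\omega(z)\,d\omega=C|z|^{-5}$, so that $|k(n)-K(n)|\le C|n|^{-5}$. We conclude by \eqref{eq:split} and \eqref{eq:lip}.
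\end{proof}

\subsection{Excluding infinite and small contours}

From now on, a \emph{contour} is a connected component $\Gamma\subset\R^2$ of the union of the contour edges. Its \emph{faces} are the components of $\R^2\setminus\Gamma$. The spins of a face that are adjacent to $\Gamma$ all have the same sign, which we call the sign of the face. A bounded contour has one unbounded face and at least one bounded face of the opposite sign.

In proving Proposition \ref{prop:weak} we may assume that all contours are bounded. Indeed, regard $\sigma$ as a configuration on $\Lambda_{nL}$, and set one row and one column to $+1$. This changes $F$ and $N$ by $O(n)$, which is negligible compared with $n^2$ as $n\to\infty$.

We may also assume that \emph{every bounded face has perimeter larger than $2.75\,\lambda$}. If a face $U$ violates this condition, flip all the spins in $U$. This erases the edges of $\partial U$ and removes at most $N(U)$ corners. By Lemma \ref{lem:small}, it lowers $F$ by at least
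\[
JP(U)-G(U)-|B||U|\ge cJN(U).
\]
So the bound for the new configuration implies the bound for the old one, provided its constant $c$ is small enough. The procedure terminates because $P$ decreases.

\subsection{Lengths of parallel curves}

In the spirit of \cite{GS16}, we call a contour point \emph{good} if there is no corner within $\ell^\infty$-distance $4D$ of it, and \emph{bad} otherwise. Within that distance of a good point, the contours are parallel straight lines.

For a face $U$ of $\Gamma$, let $P_U^b$ be the length of the bad part of $\partial U$, and let $n_U$ be the number of right angles of $U$. Let $L_U^b(x)$ be the length of the set of points of $U$ that lie at Euclidean distance $x$ from $\Gamma$ and whose nearest point on $\Gamma$ is bad. The next lemma adapts an argument of Sz.-Nagy \cite{SN59}.

\begin{lemma}\label{lem:par}
For almost every $x\in(0,D)$,
\[
P_U^b-L_U^b(x)\ge
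\begin{cases}
\frac1{10}n_U\mathbf 1_{x\ge1/4}-2\pi x&\text{if $U$ is unbounded},\\[3pt]
\max\big\{\frac1{10}n_U\mathbf 1_{x\ge1/4},\ \min\{P_U^b,8x\}\big\}&\text{if $U$ is bounded}.
\end{cases}
\]
\end{lemma}

\begin{proof}
Let $U_x$ be the set of points of $U$ at distance more than $x$ from $\Gamma$. Except for finitely many $x$, its boundary consists of disjoint simple closed curves, made of segments and circular arcs that move with unit normal speed. Orient them with $U_x$ on the left. The arcs then turn to the right, while each vertex turns to the left by an angle $\beta<\pi$.

Let $\tau$ be the unit tangent, and $\tau_1,\tau_2$ its values on the two sides of a vertex. The length of $\partial U_x$ in a norm $\|\cdot\|$ has derivative
\[
\int_{\rm arcs}\|\tau\|\,|d\theta|-\sum_{\rm vertices}\tan\frac\beta2\,\big(\|\tau_1\|+\|\tau_2\|\big).
\]
At a vertex, interpolate the tangent by $\tau(\theta)=(\sin(\beta-\theta)\,\tau_1+\sin\theta\,\tau_2)/\sin\beta$. The triangle inequality gives $\int_0^\beta\|\tau\|\,d\theta\le\tan\frac\beta2\,(\|\tau_1\|+\|\tau_2\|)$. Hence a counterclockwise curve contributes at most $-\kappa$ to the derivative, and a clockwise curve at most $\kappa$. Here $\kappa=\int_0^{2\pi}\|(\cos\theta,\sin\theta)\|\,d\theta$, which is $2\pi$ for the Euclidean norm and $8$ for the $\ell^1$ norm.

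The closed $x$-neighborhood of $\Gamma$ is connected. So there is exactly one clockwise curve if $U$ is unbounded, and none if $U$ is bounded.

For $x<D$, the part of $\partial U_x$ with good nearest point is straight and has piecewise constant length. The bounds on the derivative therefore hold for the bad part alone. Its length has no upward jumps, because a ray issuing from $\Gamma$ never becomes distance minimizing again once it has ceased to be so.

If $U$ is bounded, the $\ell^1$-length of the bad part starts from $P_U^b$ and decreases at rate at least $8$ until $U_x$ is empty. It dominates $L_U^b$, which gives the bound $\min\{P_U^b,8x\}$.

In the Euclidean norm, $L_U^b(x)-2\pi x$ is nonincreasing for unbounded $U$, and $L_U^b(x)$ is nonincreasing for bounded $U$. The face has $n_U+4$ reflex angles in the first case and $n_U-4$ in the second. Thus
\[
L_U^b(\tfrac14)=P_U^b\pm\frac\pi2-\Big(\frac12-\frac\pi8\Big)n_U.
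\]
Since $\frac12-\frac\pi8>\frac1{10}$, the remaining bounds follow.
\end{proof}

\subsection{The trial function}

In \eqref{eq:Ghat} we take $u=1-\gamma_-\phi$ on the minus phase $E_-=E$, and $u=\gamma_+\phi$ on the plus phase $E_+$. Here $\phi$ is Lipschitz, depends on $\omega$, and equals $1$ on the contours. Since $\gamma_-+\gamma_+=1$, the function $u$ is continuous, and
\begin{equation}\label{eq:I}
\widehat G\le I_-+I_+,\qquad I_\pm=\int d\omega\,\rho\,\gamma_\pm^2\int_{E_\pm}\Big(\phi^2+\frac{|\nabla\phi|^2}{\omega^2}\Big)dx.
\end{equation}
Choose integers $a_\pm=h_\pm+O(1)$ with $0\le p_\pm-V_\pm'(a_\pm)\le CD^{-2}$, and define
\begin{equation}\label{eq:phi}
\varphi_\pm(x)=2\int_0^\infty\rho\,\gamma_\pm^2\,\frac{\sinh^2\big(\omega(a_\pm/2-x)_+\big)}{\cosh^2(\omega a_\pm/2)}\,d\omega.
\end{equation}
One has $\varphi_\pm(x)\le C/x$, and $\varphi_\pm(x)\ge c/x$ for $\frac14\le x\le a_\pm/4$. Let $P^b$ be the total length of the bad points. Let $L_\pm^b(x)$ be the length of the set of points of $E_\pm$ that lie at distance $x$ from the union of the contours and have a bad nearest point.

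\begin{lemma}\label{lem:trial}
There are a constant $C_2$ and a choice of $\phi$ such that, with $\widetilde\varphi_\pm=(\varphi_\pm-C_2D^{-2})_+$,
\[
I_\pm\le p_\pm|E_\pm|+\tfrac12M_\pm P+CN-\int_0^\infty\widetilde\varphi_\pm(x)\big(P^b-L_\pm^b(x)\big)dx.
\]
\end{lemma}

\begin{proof}
We work in one phase and drop the index $\pm$. Let $d$ be the distance from the union of the contours, and let
\[
\phi_\ell(x)=\frac{\cosh\big(\omega(\ell/2-x)_+\big)}{\cosh(\omega\ell/2)}.
\]
Write $I^{(1)}$ for the one-dimensional version of the quadratic form $I$. On an interval of length $\ell$ with boundary values $1$, this form is minimized by $\phi_\ell(d)$, and the minimum is $V(\ell)$.

Our basic choice is $\phi=\phi_a(d)$. Its energy density is $V'(a)+\varphi(d)$, and
\begin{equation}\label{eq:tangent}
2\int_0^\infty\varphi\,dx=V(a)-aV'(a)\le M+a\big(p-V'(a)\big)\le M+C/D.
\end{equation}

\emph{Correction in narrow strips.} A \emph{strip} is a maximal rectangle formed by identical chords of the phase, of length $\ell\le a$, in consecutive rows or columns. Since the contours are bounded, each strip has two ends, and each end contains a corner. So there are at most $CN$ strips.

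In a strip longer than $4a$, let $\eta\in[0,1]$ be a function of the longitudinal coordinate that vanishes within distance $a$ of the ends, equals $1$ beyond distance $2a$, and satisfies $|\eta'|\le1/a$. Where $\eta\ne0$, the function $d$ is the distance from the two long sides. These regions are disjoint for different strips. In each of them we add $\theta\eta\zeta$ to $\phi$, where
\[
\zeta=\phi_\ell(d)-\phi_a(d),\qquad\varepsilon=I^{(1)}(\zeta)=I^{(1)}(\phi_a(d))-V(\ell),\qquad\theta=\min\big\{1,C_1(a\varepsilon)^{-1/2}\big\}.
\]
The function $\zeta$ vanishes on the sides. By the Poincar\'e inequality, the longitudinal derivative therefore costs at most $\frac2a\theta^2a^2\varepsilon\le2C_1^2$ per strip, and $CN$ in total.

The energy of each cross section decreases by $(2\theta\eta-\theta^2\eta^2)\varepsilon$, equally on its two halves. We claim that it is at most $p\ell+M$ where $\eta=1$. If $\theta=1$, it equals $V(\ell)\le p\ell+M$. If $\theta<1$, the decrease is at least $\theta\varepsilon\ge C_1^2/a$, while the initial value is at most $p\ell+M+C/D$ by \eqref{eq:tangent}. The claim follows if $C_1$ is large.

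\emph{Points with good nearest point.} These points fill segments normal to the contours. Consider the segment issuing from a good point. Let $t$ be its length, and $\ell$ the length of the chord that contains it. If $\ell\le a$, the segment is half of a cross section on which $\eta=1$. If $\ell>a$, then $t\ge a/2$ and there is no correction, so the energy of the segment is
\[
V'(a)\,t+\tfrac12\big(V(a)-aV'(a)\big)\le pt+\tfrac12\big(V(a)-pa\big).
\]
In both cases the energy is at most $pt+M/2$. Altogether, these points contribute at most $p$ times their area, plus $\frac12M(P-P^b)$.

\emph{Points with bad nearest point.} By the coarea formula, they contribute at most $p$ times their area, plus $\int\varphi L^b\,dx$. Those with $d<a/2$ lie within distance $CD$ of a corner, so $\int_0^{a/2}L^b\,dx\le CD^2N$. Hence
\[
\int\varphi L^b\,dx\le\int\widetilde\varphi L^b\,dx+CN.
\]
For large $D$ we have $\varphi-\widetilde\varphi=C_2D^{-2}$ on $[0,a/4]$. By \eqref{eq:tangent}, a sufficiently large $C_2$ gives $2\int\widetilde\varphi\,dx\le M$. Adding the contributions proves the lemma.
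\end{proof}

\subsection{Excluding corners}

The last ingredient says that the gain inside a contour exceeds the loss outside it. This is the step that determines the admissible ratio $h_+/h_-$. The proof is in the Appendix.

\begin{lemma}\label{lem:num}
For large $D$ and both choices of sign,
\[
\int_0^\infty\widetilde\varphi_\mp(x)\min\{2.75\,\lambda,8x\}\,dx-2\pi\int_0^\infty x\,\widetilde\varphi_\pm(x)\,dx\ge cD.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:weak}]
Combining Lemma \ref{lem:yuk}, \eqref{eq:I}, Lemma \ref{lem:trial} and \eqref{eq:param}, we find
\begin{equation}\label{eq:almost}
F\ge-p_+L^2-CN+\sum_\pm\int_0^\infty\widetilde\varphi_\pm\,\big(P^b-L_\pm^b\big)dx.
\end{equation}
A point of $E_\pm$ whose nearest contour is $\Gamma$ lies in a face of $\Gamma$ of sign $\pm$. Each edge of $\Gamma$ borders exactly one face of each sign. Hence
\[
P^b-L_\pm^b\ge\sum_U\big(P_U^b-L_U^b\big),
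\]
where the sum runs over the faces of sign $\pm$ of all the contours in one period.

Every bounded face has $P_U^b\ge2.75\,\lambda$. Indeed, either its whole boundary is bad, or one of its sides contains a good point, and then that side has a bad portion of length $4D>2.75\,\lambda$.

Fix a contour with $N_\Gamma$ corners. Each corner is a right angle of some face, so $\sum_Un_U\ge N_\Gamma$. Apply Lemma \ref{lem:par}. For the bounded faces, use the bound $n_U/10$ when $\frac14\le x\le\sqrt D$, and the bound $\min\{P_U^b,8x\}$ for the other values of $x$. Omitting the interval $[\frac14,\sqrt D]$ lowers the first integral in Lemma \ref{lem:num} by at most $C\sqrt D$. The contribution of the contour to \eqref{eq:almost} is therefore at least
\[
cN_\Gamma\log D+cD-C\sqrt D.
\]
Since $\log D\ge cJ$, the sum over the contours absorbs the error $CN$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:weak}]
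(i) Consider first a nonuniform configuration that depends on one coordinate only. Then $G=\widehat G$. Take $\phi=\phi_\ell(d)$ in each stripe of width $\ell$. By \eqref{eq:I},
\begin{equation}\label{eq:1d}
F+p_+L^2\ge L\sum_{\rm stripes}\big(M_\pm+p_\pm\ell-V_\pm(\ell)\big)\ge0,
\end{equation}
where $\pm$ is the sign of the stripe. The first inequality is an equality if and only if the trial function is the minimizer in \eqref{eq:Ghat}, that is, if and only if it is $C^1$ across each wall. For adjacent stripes of widths $\ell_-,\ell_+$, this means
\[
\tanh\frac{\omega h_+}2\tanh\frac{\omega\ell_-}2=\tanh\frac{\omega h_-}2\tanh\frac{\omega\ell_+}2\qquad\text{for all }\omega>0.
\]
Expanding at $\omega=0$, we see that this is equivalent to the equality of the unordered pairs $\{h_+,\ell_-\}$ and $\{h_-,\ell_+\}$.

On the plateau, the state $\sigma_s(h_-,h_+)$ saturates both inequalities in \eqref{eq:1d}. Thus $\mathcal E(h_-,h_+)=-2p_+$, and \eqref{eq:main} is Proposition \ref{prop:weak}.

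If $D$ divides $L$, a minimizer must have $N=0$. It is not uniform, since $p_\pm>0$, so it saturates \eqref{eq:1d}. If $h_-\ne h_+$, this forces $\ell_\pm=h_\pm$ for all stripes. If $h_-=h_+=h$, all stripes have the same width $\ell$, which maximizes both $V_\pm(\ell)-p_\pm\ell$. By strict concavity $\ell=h$, except at the two vertices mentioned in the footnote.

We also check that the plateaus cover the line $B=0$. If $h_-=h_+=h$, then $\gamma_\pm=\frac12$, and $V_\pm=V$ does not depend on $h$. Every large $J$ equals $\max_\ell(V(\ell)-p\ell)$ for some small $p>0$. Then $(J,0)\in\mathcal P(h,h)$, where $h$ is a maximizer.

(ii) Let $f=\pi^{-1}\arccos b$. Round $f\pi\lambda/\sin\pi f$ and $(1-f)\pi\lambda/\sin\pi f$ to integers $h_-\le h_+$. Since $\frac16<\cos\frac{4\pi}9$, we have $h_+\le\frac54h_-$ for large $J$. By Lemma \ref{lem:asym}, the choice $p_\pm=V_\pm'(h_\pm)$ in \eqref{eq:param} reproduces $J$ up to $O(D^{-1})$ and $B$ up to $O(D^{-2})$.

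Now put $p_+=V_+'(h_+)+\alpha D^{-2}$ and $p_-=p_++B$. For bounded $\alpha$ and large $D$,
\[
M_-+M_+=2J-\alpha D^{-1}+O(D^{-1}),
\]
with an implied constant independent of $\alpha$. By continuity, \eqref{eq:param} has a solution with a fixed $A$.

The first inequality in \eqref{eq:1d} is an equality for $\sigma_s(h_-,h_+)$, and each term of the sum is $O(D^{-2})$. So $\mathcal E(h_-,h_+)=-2p_++O(D^{-3})$. Proposition \ref{prop:weak} and Lemma \ref{lem:asym} now give the lower bound and the formula for $e_0$.

The same argument applies for $b$ slightly larger than $\frac16$, and spin flip extends the formula to negative $b$. Finally, $e_0$ is concave in $B$, and $1-m$ belongs to its superdifferential. Difference quotients with step $\lambda^{-1/2}$ in $b$ give the formula for $m$.
\end{proof}

\section*{Appendix. Proof of Lemma \ref{lem:num}}

Measure lengths in units of $D$, so that $h_\pm=(1\pm u)/2$ with $0\le u\le\frac19$. As $D\to\infty$, the functions $D\widetilde\varphi_\pm(Dx)$ are bounded by $C/x$ and converge, uniformly in $u$, to
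\[
\varphi_\pm^0(x)=8\int_0^\infty Q^2\,\frac{\sinh^2\big(\omega(h_\pm/2-x)_+\big)}{\sinh^2(\omega h_\pm/2)}\,d\omega.
\]
By Lemma \ref{lem:asym}, $2.75\,\lambda/(8D)\ge x_0:=0.1075$ for large $D$. It therefore suffices to prove the strict inequalities
\begin{equation}\tag{A.1}\label{eq:A1}
\int_0^\infty\min\{x,x_0\}\,\varphi_\mp^0\,dx>\frac\pi4\mu_\pm,\qquad\mu_\pm:=\int_0^\infty x\,\varphi_\pm^0\,dx,
\end{equation}
on the compact interval $0\le u\le\frac19$.

We have $\int_0^yx\sinh^2(\omega(y-x))\,dx=(\sinh^2\omega y-\omega^2y^2)/(4\omega^2)$, and this quantity divided by $y^4$ increases with $y$. Consequently
\[
\int_0^\infty\min\{x,x_0\}\,\varphi_\pm^0\,dx\ge(1-\epsilon_\pm)\mu_\pm,\qquad\epsilon_\pm=\Big(1-\frac{0.43}{1\pm u}\Big)^4,
\]
and
\[
\mu_\pm=\int_0^\infty\frac{2Q^2}{\omega^2}\Big(1-\frac{(\omega h_\pm/2)^2}{\sinh^2(\omega h_\pm/2)}\Big)d\omega.
\]
In particular $\mu_+\ge\mu_-$. Since $\epsilon_+<0.15<1-\frac\pi4$, the case of \eqref{eq:A1} with $\varphi_+^0$ on the left follows.

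For the other case, \eqref{eq:int} gives
\[
\mu_\pm=\mu-\frac{(1\pm u)^2}8\Big(1\mp\frac\pi2(1\mp u)\tan\frac{\pi u}2\Big),\qquad\mu:=\int_0^\infty\frac{2Q^2}{\omega^2}\,d\omega.
\]
Note that
\[
Q=\frac{\cosh(\omega/2)-\cosh(u\omega/2)}{2\sinh(\omega/2)}\ge\frac{1-u^2}2\tanh\frac\omega4.
\]
Using $\int_0^\infty y^{-2}\tanh^2y\,dy=14\zeta(3)/\pi^2$, we get $\mu\ge(80/81)^2\cdot7\zeta(3)/(4\pi^2)>0.2079$. The partial fraction expansion of the tangent shows that $(1-u^2)\tan\frac{\pi u}2\le\frac{\pi u}2$. Therefore
\[
\mu_-\ge0.2079-\frac18\Big((1-u)^2+\frac{\pi^2}4u(1-u)\Big)>0.0786,\qquad\mu_+-\mu_-\le\frac{\pi^2-8}{16}\,u\le0.117\,u.
\]
It follows that
\[
\epsilon_-+\frac\pi4\,\frac{\mu_+-\mu_-}{\mu_-}\le(0.57-0.43\,u)^4+1.17\,u.
\]
The right side is convex in $u$. It is less than $0.106$ at $u=0$ and less than $0.205$ at $u=\frac19$. Since $1-\frac\pi4>0.214$, we obtain $(1-\epsilon_-)\mu_->\frac\pi4\mu_+$, which completes the proof of \eqref{eq:A1}. \qed

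\end{document}
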